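\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\db{\bar\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Stable isotopy of symplectic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\baselineskip 16pt

\noindent {\bf Abstract.} We prove that any two homologous symplectic surfaces in a closed symplectic $4$-manifold become symplectically isotopic after adding a common symplectic surface and resolving the intersections. For hyperplane sections with Weinstein complement no auxiliary surface is needed: their high multiples are symplectically isotopic. For algebraic classes in a projective surface, the resulting surfaces are isotopic to complex curves.

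\section{Introduction and statement of the results}

The isotopy problem asks to what extent a symplectic surface in a closed symplectic $4$-manifold $(X,\omega)$ is determined by its homology class. Fintushel and Stern \cite{FS1} found infinitely many homologous nonisotopic symplectic tori. Many other constructions followed, in other classes and in higher genus (\cite{EP}, \cite{PPV}, \cite{S}; see the survey \cite{V2}). Vidussi \cite{V1} showed that the phenomenon occurs even for a primitive class in a manifold homeomorphic to $E(1)$.

Positive answers are scarcer. Some concern rational and ruled manifolds and tubular neighborhoods, where holomorphic curves can be deformed (see \cite{ST}, \cite{HI}). Others concern the special surfaces of large degree constructed by Donaldson \cite{D1}, which Auroux \cite{A1} proved to be unique up to isotopy. None applies to arbitrary surfaces in an arbitrary manifold.

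Since the homology class does not classify symplectic surfaces, it is natural to ask which part of their knotting survives stabilization. We show that none of it does. All surfaces below are closed and embedded, and a symplectic isotopy is an isotopy through symplectic surfaces. If two symplectic surfaces $\Sigma$ and $H$ meet transversally and positively, we denote by $\Sigma\# H$ the usual resolution of $\Sigma\cup H$, in which each node $z_1z_2=0$ is replaced by $z_1z_2=\epsilon$. It is well defined up to symplectic isotopy.

\begin{theorem}\label{sum}
Let $\Sigma_0,\Sigma_1$ be homologous symplectic surfaces in a closed symplectic $4$-manifold $(X,\omega)$. After a symplectic isotopy of $\Sigma_1$, there is a connected symplectic surface $H$, meeting both transversally and positively, such that $\Sigma_0\# H$ and $\Sigma_1\# H$ are symplectically isotopic. If $[\omega]$ is integral, $H$ can be chosen Poincar\'e dual to $k[\omega]$ for any sufficiently large $k$.
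\end{theorem}

There is no hypothesis on $X$, on the class, or on the complements of the surfaces. In particular, an isotopy invariant of symplectic surfaces that takes values in an abelian group and is additive under $\#$ depends only on the homology class. The main step, Theorem \ref{absorb}, is proved for symplectic hypersurfaces in every dimension.

There is a second stabilization, which involves no auxiliary surface. Call $\Sigma$ a {\it hyperplane section} if it is Poincar\'e dual to a positive multiple of $[\omega]$. Identify a neighborhood of $\Sigma$ with a disk bundle in its normal bundle $\pi:\nu\to\Sigma$, and let $w$ be the tautological section of $\pi^*\nu$. The $k$-th {\it multiple} of $\Sigma$ is the symplectic surface
\begin{equation}\label{multiple}
k\Sigma=\{w^k+\epsilon\,\pi^*a=0\},
\end{equation}
where $a$ is a section of $\nu^k$ with nondegenerate positive zeros and $\epsilon>0$ is small.

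\begin{theorem}\label{cable}
Let $\Sigma_0,\Sigma_1$ be hyperplane sections of a closed symplectic $4$-manifold, both with Weinstein complement. Let $a_0,a_1$ be positive integers with $a_0[\Sigma_0]=a_1[\Sigma_1]$ in $H_2(X,\Z)$. Then $ka_0\Sigma_0$ and $ka_1\Sigma_1$ are symplectically isotopic for all sufficiently large $k$.
\end{theorem}

The Weinstein condition is recalled in Section 4. Giroux \cite{G} proved that Donaldson's construction produces Weinstein complements. Our proof gives a stable converse: every hyperplane section with Weinstein complement has multiples that come from Donaldson's construction. The hypothesis cannot be dropped. Indeed $T^4$ has disconnected hyperplane sections (an example of Auroux, see \cite{G}), and their multiples are disconnected, while Donaldson's surfaces are connected.

In the K\"ahler case one would like every symplectic surface in an algebraic class to be isotopic to a complex curve. This is false by \cite{FS1}, but it is stably true.

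\begin{corollary}\label{alg}
Let $X$ be a smooth complex projective surface with an integral K\"ahler form, and let $\Sigma$ be a symplectic surface Poincar\'e dual to a class of type $(1,1)$. There is a symplectic surface $H$, meeting $\Sigma$ transversally and positively, such that both $H$ and $\Sigma\# H$ are symplectically isotopic to smooth complex curves. If $\Sigma$ is a hyperplane section with Weinstein complement, then $k\Sigma$ is symplectically isotopic to a smooth complex curve for all large $k$.
\end{corollary}

The closest earlier statements known to us are combinatorial: the stable equivalence of braid monodromy factorizations of plane curves, due to Kharlamov and Kulikov \cite{KK}, and Auroux's stable classification of Lefschetz fibrations \cite{A3}. Our proofs instead rest on the estimated transversality of Donaldson and Auroux. Auroux's uniqueness theorem does not apply directly to $\Sigma\# H$ or to $k\Sigma$, because the sections that define them are not uniformly transverse to zero. For Theorem \ref{sum} we measure transversality against a weight and then deform the weight to a constant. For Theorem \ref{cable} the natural weight varies too fast for this. There we control the critical values of a function $u/s^k$, which has a pole of order $k$ along $\Sigma$. The idea of studying such a function comes from the work of Giroux and Pardon \cite{GP} on Stein domains.

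\section{Transversality with weights}

In this section $(X,\omega)$ is closed, of dimension $2n\geq4$, and $[\omega]$ is integral. Fix a compatible almost complex structure $J$. Let $L$ be a Hermitian line bundle with a connection of curvature $-2\pi i\omega$, and let $E$ be another Hermitian line bundle with a unitary connection.

All norms and distances refer to the metric $g_k=k\,\omega(\cdot,J\cdot)$, whose distance function is denoted by $d_k$. Sections of $E\otimes L^k$ depend on $k$, although we omit the index, and all statements are meant for large $k$. The letters $c,C$ denote positive constants independent of $k$.

A {\it weight} is a positive function $\rho$ on $X$ with $|\log\rho(x)-\log\rho(y)|\leq Cd_k(x,y)$. For a section $v$ of $E\otimes L^k$ put
$$
\|v\|_\rho=\sup_X\ \rho^{-1}\Big(\sum_{j\leq3}|\nabla^jv|+\sqrt k\sum_{j\leq2}|\nabla^j\db v|\Big).
$$
We call $v$ {\it $\rho$-bounded} if $\|v\|_\rho\leq C$, and {\it $\rho$-transverse} if $|v|+|\partial v|\geq c\rho$ everywhere.

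A section with $|\db v|<|\partial v|$ along its zero set cuts out a symplectic submanifold. Hence a section that is $\rho$-bounded and $\rho$-transverse has symplectic zero set, with tangent spaces within $O(k^{-1/2})$ of complex subspaces. When $\rho=1$ we call it a {\it Donaldson section}, and its zero set a {\it Donaldson hypersurface}. Donaldson hypersurfaces are connected (\cite{D1}, \cite{A1}). We use three further known results.

\medskip
\noindent{\bf (A) Uniqueness} (\cite{A1}). The zero sets of two sequences of Donaldson sections of $E\otimes L^k$ are symplectically isotopic for large $k$. The two sequences may be defined using different connections and different compatible structures $J_0,J_1$. Given a path $J_\tau$ of compatible structures from $J_0$ to $J_1$, the isotopy can be chosen through submanifolds whose tangent spaces are within $O(k^{-1/2})$ of being $J_\tau$-complex for some $\tau$.

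\medskip
\noindent{\bf (B) Peak sections} (\cite{D1}, \cite{A2}). Every $x\in X$ is the center of coordinates $z_1,\dots,z_n$ in which $g_k$ and $J$ are standard up to $O(k^{-1/2})$, in $C^3$ on balls of fixed radius. There is a section $e_x$, supported in $B(x,k^{1/6})$, with $|e_x|\geq c$ on $B(x,3)$. Each of the {\it peak sections} $\xi=e_x,z_1e_x,\dots,z_ne_x$ satisfies
$$
\sum_{j\leq3}|\nabla^j\xi|+\sqrt k\sum_{j\leq2}|\nabla^j\db\xi|\leq Ce^{-cd_k(x,\cdot)^2}.
$$
Suppose that $x$ lies in a fixed compact subset of an open set on which $J$ is integrable and the bundles are holomorphic. Then the peak sections can be taken to be cutoffs of holomorphic sections, and $\db\xi$ and its derivatives are $O(k^{-\infty})$, that is, smaller than any power of $1/k$.

\medskip
\noindent{\bf (C) Local transversality} (\cite{D2}, \cite{A1}, \cite{A4}). For $q\leq n$ there is $b>0$ with the following property. Let $0<\delta<1/4$ and $\eta=\delta(\log1/\delta)^{-b}$. Let $f_\tau$ be a continuous one-parameter family of maps from the ball of radius $2$ in $\C^n$ to $\C^q$, with $|f_\tau|\leq1$ and $|\db f_\tau|_{C^1}\leq\eta$. Then there is a continuous path $p_\tau\in\C^q$, with $|p_\tau|\leq\delta$, such that at each point of the unit ball either $|f_\tau-p_\tau|\geq\eta$ or $df_\tau$ has a right inverse of norm at most $1/\eta$.

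\medskip
The next proposition is Donaldson's globalization argument, in the abstract form of \cite{A2}, with weights added. Let $\rho_\tau$ be weights and let $u_\tau$ be $\rho_\tau$-bounded sections, with constants independent of $\tau$. Both depend continuously on $\tau$ in a compact interval, which may depend on $k$ or reduce to a point. Let $S\subset X$ be a subset, possibly depending on $k$. For a section $v$ and $y\in S$, let $Q(v,y)\geq0$ be a quantity satisfying
$$
|Q(v,y)-Q(v',y)|\leq C\sum_{j\leq2}|\nabla^j(v-v')(y)|.
$$

\begin{proposition}\label{global}
Assume that there are $r,c,b>0$ such that the following holds for every small $\delta>0$ and every $k\geq k(\delta)$.
\begin{itemize}
\item[$(*)$] Let $x\in S$, and let $v_\tau$ be a continuous family with $\|v_\tau-u_\tau\|_{\rho_\tau}\leq1$. Then there is a continuous family $\xi_\tau$ of linear combinations of the peak sections at $x$, with coefficients at most $\delta\rho_\tau(x)$, such that
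$$
Q(v_\tau+\xi_\tau,y)\geq c\,\delta(\log1/\delta)^{-b}\rho_\tau(y)\qquad\mbox{for }y\in S\cap B(x,r).
$$
\end{itemize}
Then for every $\alpha>0$ there are $\eta>0$ and, for large $k$, a continuous family $v_\tau$ with $\|v_\tau-u_\tau\|_{\rho_\tau}\leq\alpha$ and $Q(v_\tau,\cdot)\geq\eta\rho_\tau$ on $S$. The difference $v_\tau-u_\tau$ is a combination of $O(k^n)$ peak sections, the coefficients of those centered at $x$ being at most $\rho_\tau(x)$.
\end{proposition}

\begin{proof}
We omit $\tau$ from the notation. Choose a maximal $r$-separated subset of $S$. For a large number $D$, to be fixed below, split it into $N\leq CD^{2n}$ subsets $\Gamma_1,\dots,\Gamma_N$, each $D$-separated.

Suppose that for each $x\in\Gamma_j$ we are given a combination $\xi_x$ of the peak sections at $x$, with coefficients at most $\delta\rho(x)$. We have $\rho(x)\leq e^{Cd_k(x,y)}\rho(y)$, and the Gaussian decay in (B) dominates this exponential. It follows that $\|\sum_x\xi_x\|_\rho\leq C\delta$. It also follows that on $B(x,r)$ the terms $\xi_{x'}$ with $x'\neq x$ change $Q$ by at most $C\delta e^{-cD^2}\rho$. These constants do not depend on $D$.

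Write $\eta(\delta)=c\,\delta(\log1/\delta)^{-b}$. Fix small numbers $\delta_1,\kappa>0$ and set $\delta_{j+1}=\kappa\eta(\delta_j)\leq\delta_j/2$. At the $j$-th step, apply $(*)$ with $\delta=\delta_j$ to the family obtained so far, at every point of $\Gamma_j$, and add all the resulting perturbations. The total perturbation has norm at most $2C\delta_1$, which is less than $\min(\alpha,1)$ if $\delta_1$ is small.

By induction $\log(1/\delta_j)\leq Cj^2$, with $C$ independent of $D$. Hence $(\log1/\delta_j)^b\leq CD^{4nb}$ for $j\leq N$. We can therefore fix $D$ so large that the interference between different points of $\Gamma_j$ is at most $\eta(\delta_j)\rho/3$. The steps after the $j$-th change $Q$ by at most $2C\kappa\eta(\delta_j)\rho$, which is less than $\eta(\delta_j)\rho/3$ if $\kappa$ is small.

At the end, $Q\geq\eta(\delta_N)\rho/3$ on $S$. The finitely many values of $\delta$ that we used do not depend on $k$.
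\end{proof}

For a subspace $V\subset T_yX$, write $\partial_Vv$ for the restriction of $\partial v$ to $V$. Condition $(*)$ holds in the following two cases.
\begin{itemize}
\item[(a)] $S=X$ and $Q=|v|+|\partial v|$, with arbitrary weights. The functions $f_\tau=v_\tau/(C\rho_\tau(x)e_x)$ are bounded by $1$ on a fixed ball around $x$, and $\db f_\tau=O(k^{-1/2})$ in $C^1$. Apply (C), and take $\xi_\tau=-C\rho_\tau(x)p_\tau e_x$, after dividing $\delta$ by $C$.
\item[(b)] $\rho=1$, $S=\Sigma$ is a fixed closed $J$-complex submanifold, and $Q=|v|+|\partial_{T\Sigma}v|$. Apply (C) in the same way to the restriction of $v/e_x$ to $\Sigma$, in a chart of $\Sigma$ as in (B). This case is well known; see for instance \cite{M}.
\end{itemize}
Start from the zero section, apply case (a), and then apply case (b) with a small $\alpha$. We obtain a Donaldson section $h$ of $L^k$ such that
\begin{equation}\label{rel}
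|h|+|\partial h|\geq c\ \mbox{ on }X,\qquad |h|+|\partial_{T\Sigma}h|\geq c\ \mbox{ on }\Sigma.
\end{equation}

\section{Sums with Donaldson hypersurfaces}

We keep the setting of Section 2. Let $\Sigma\subset X$ be any closed symplectic submanifold of codimension $2$, and choose $J$ so that $\Sigma$ is $J$-complex. Let $E$ be the line bundle with $c_1(E)$ dual to $\Sigma$. It has a section $s$ that vanishes transversally exactly on $\Sigma$, with complex linear derivative there.

Since $\db s$ vanishes on $\Sigma$, the rescaled section $\ell=\sqrt k\,s$ satisfies
\begin{equation}\label{ell}
|\db\ell|\leq Ck^{-1/2}|\ell|,\qquad |\nabla^j\ell|\leq C,\qquad|\nabla^j\db\ell|\leq Ck^{-1/2}\qquad(1\leq j\leq3).
\end{equation}
Moreover $|\ell|$ is comparable to $d_k(\cdot,\Sigma)$, and $|\partial\ell|\geq c$ wherever $|\ell|\leq1$.

Let $h$ be any Donaldson section of $L^k$ satisfying (\ref{rel}), and let $H$ be its zero set. Then $\ell h$ is a section of $E\otimes L^k$ that vanishes on $\Sigma\cup H$. We first smooth its zero set in a controlled way.

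\begin{proposition}\label{smoothing}
There are a $1$-bounded section $u$ of $E\otimes L^k$ and constants $t_0,c,C>0$ such that, for $0<t\leq t_0$, the section $\sigma_t=\ell h+tu$ satisfies
\begin{equation}\label{key}
|\sigma_t|+|\partial\sigma_t|\geq c\,(t+|\ell|),\qquad|\db\sigma_t|\leq Ck^{-1/2}(t+|\ell|).
\end{equation}
If $n=2$, then $u$ does not vanish at any point of $\Sigma\cap H$.
\end{proposition}

\begin{proof}
Put $\mu=|\ell|+|h|$ and $Y=\Sigma\cap H$. By (\ref{rel}) and the bounds on second derivatives, there is $\epsilon>0$ such that $\partial\ell$ and $\partial h$ are uniformly linearly independent on $\{\mu\leq\epsilon\}$. On this set let $V=\ker\partial\ell\cap\ker\partial h$. By the implicit function theorem, after decreasing $\epsilon$, every point of the set lies within distance $C\mu$ of $Y$.

We apply Proposition \ref{global} to the zero section, with $\rho=1$, $S=Y$ and $Q=|v|+|\partial_Vv|$. To check $(*)$ at $x\in Y$, write $\ell$ and $h$ as functions, using a fixed local frame of $E$ and the peak section of $L^k$ at $x$. Complete them by $n-2$ linear combinations of the $z_j$ that give unitary coordinates on $V_x$. This gives a chart on a ball of fixed radius, with uniformly bounded derivatives and with $\db$ of size $O(k^{-1/2})$. In this chart $Y$ is a coordinate subspace, and $TY$ is within $O(k^{-1/2})$ of $V$. So $(*)$ follows from (C), applied to the restriction of $v/e_x$ to that subspace. When $n=2$ the subspace is a point and $(*)$ is immediate.

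We obtain a $1$-bounded section $u$ such that, after decreasing $\epsilon$ again,
\begin{equation}\label{uY}
|u|+|\partial_Vu|\geq c\qquad\mbox{on }\{\mu\leq\epsilon\}.
\end{equation}
For $n=2$ we have $V=0$, which gives the last assertion. The second inequality in (\ref{key}) follows from (\ref{ell}).

For the first inequality, we claim that for some $\epsilon'>0$
\begin{equation}\label{product}
\min(|\ell|,|h|)\leq\epsilon'\quad\Longrightarrow\quad|\partial(\ell h)|=|\ell\,\partial h+h\,\partial\ell|\geq c\mu.
\end{equation}
If $\mu\leq\epsilon$, this follows from the independence of $\partial\ell$ and $\partial h$. Suppose that $\mu>\epsilon$ and $|h|\leq\epsilon'$. Then $|\ell\,\partial h|\geq c\mu$ by (\ref{rel}), while $|h\,\partial\ell|\leq C\epsilon'$, so it suffices to take $\epsilon'$ small compared with $\epsilon$. The case $\mu>\epsilon$, $|\ell|\leq\epsilon'$ is the same with the two sections exchanged.

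Now fix a large constant $M$, and then a small $t_0$. Every point falls into one of three cases.

If $\min(|\ell|,|h|)>\epsilon'$, then $|\ell h|\geq c(1+|\ell|)$. The term $tu$ is less than half of this, so $|\sigma_t|\geq c(1+|\ell|)/2$.

If $\min(|\ell|,|h|)\leq\epsilon'$ and $\mu\geq Mt$, then (\ref{product}) gives $|\partial\sigma_t|\geq c\mu-Ct\geq c\mu/2$. Also $2\mu\geq t+|\ell|$.

If $\mu<Mt$, then $|\ell h|\leq M^2t^2$, and $\partial(\ell h)$ vanishes on $V$. By (\ref{uY}),
$$
|\sigma_t|+|\partial\sigma_t|\geq ct-M^2t^2\geq ct/2,
$$
while $t+|\ell|\leq(M+1)t$.

In each case the first inequality in (\ref{key}) holds.
\end{proof}

By (\ref{key}), the zero sets of the sections $\sigma_t$, $0<t\leq t_0$, form a smooth family of symplectic hypersurfaces, which degenerates to $\Sigma\cup H$ as $t\to0$. We now identify their isotopy class.

\begin{theorem}\label{absorb}
For large $k$ and $0<t\leq t_0$, the zero set of $\sigma_t$ is symplectically isotopic to a Donaldson hypersurface for $E\otimes L^k$. All tangent spaces in the isotopy are within $O(k^{-1/2})$ of being $J$-complex.
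\end{theorem}

\begin{proof}
It is enough to consider $\sigma=\sigma_{t_0}$. Set
$$
\rho_\tau=\tau+|\ell|,\qquad 1\leq\tau\leq\sqrt k.
$$
Since $|\nabla\ell|\leq C$ and $\tau\geq1$, these are weights, with a constant independent of $\tau$. By (\ref{ell}), $\sigma$ is $\rho_1$-bounded. As $\rho_\tau\geq\rho_1$, it is $\rho_\tau$-bounded uniformly in $\tau$. By (\ref{key}), it is $\rho_1$-transverse.

Apply Proposition \ref{global}, case (a), to the constant family $u_\tau=\sigma$ and these weights. We get a continuous family $v_\tau$ of $\rho_\tau$-bounded and $\rho_\tau$-transverse sections with $\|v_\tau-\sigma\|_{\rho_\tau}\leq\alpha$. Their zero sets form a symplectic isotopy.

If $\alpha$ is small compared with the transversality constant of $\sigma$, every section on the segment from $\sigma$ to $v_1$ is $\rho_1$-bounded and $\rho_1$-transverse. So $\sigma$ and $v_1$ have symplectically isotopic zero sets.

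At the other end, $\sqrt k\leq\rho_{\sqrt k}\leq C\sqrt k$, because $|\ell|=\sqrt k\,|s|$. Therefore $k^{-1/2}v_{\sqrt k}$ is a Donaldson section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sum}]
Assume first that $[\omega]$ is integral. For $i=0,1$, choose a compatible $J_i$ that makes $\Sigma_i$ complex and carry out the construction above. The surfaces are homologous, so we may use the same bundle $E$ for both. We obtain connected Donaldson surfaces $H_i$ for $L^k$. By (\ref{rel}), $H_i$ meets $\Sigma_i$ transversally and positively.

Near a node of $\Sigma_i\cup H_i$, the sections $\ell$ and $h$ give local coordinates $z_1,z_2$. The complex structure that they define at the node is close to $J_i$, hence tame, and $u$ does not vanish there. For fixed $k$ and small $t$, the equation $\sigma_t=0$ thus replaces $z_1z_2=0$ by $z_1z_2=-tu$, and its zero set is the resolution $\Sigma_i\#H_i$.

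By Theorem \ref{absorb}, $\Sigma_0\#H_0$ and $\Sigma_1\#H_1$ are symplectically isotopic to Donaldson surfaces for $E\otimes L^k$. By (A), they are symplectically isotopic to each other. Again by (A), there is a symplectic isotopy from $H_1$ to $H_0$, and it is induced by an ambient symplectic isotopy (\cite{A1}). Move $\Sigma_1$ by this ambient isotopy and take $H=H_0$.

For general $\omega$, choose $J_0,J_1$ as before and join them by a compatible path $J_\tau$. Let $\omega'$ be a symplectic form with rational class, close to $\omega$. There is a path $J'_\tau$ of $\omega'$-compatible structures, close to $J_\tau$, for which $\Sigma_i$ is $J'_i$-complex. If $\omega'$ is close enough to $\omega$, then $\omega$ tames every $J'_\tau$.

Apply the construction to an integral multiple of $\omega'$. The surfaces $H_i$ and $\Sigma_i\#H_i$, and all the surfaces in the isotopies between them, have tangent planes within $O(k^{-1/2})$ of being complex for some $J'_\tau$. For large $k$ they are therefore $\omega$-symplectic. We conclude as before, using an ambient isotopy that preserves $\omega$.
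\end{proof}

\section{Multiples of Weinstein hyperplane sections}

In this section $X$ has dimension $4$ and $\Sigma$ is a hyperplane section. We rescale $\omega$ so that $[\omega]$ is dual to $\Sigma$.

Choose a complex structure on $\Sigma$, and a Hermitian holomorphic structure on $\nu$ with curvature $-2\pi i\omega|_\Sigma$. On the complement of the zero section put
$$
\phi_0=|w|^2-\log|w|^2,\qquad\lambda_0=-\frac1{4\pi}\,d\phi_0\circ J.
$$
Then $d\lambda_0=\frac i{2\pi}\partial\db\phi_0$ extends to a K\"ahler form near the zero section. By the symplectic neighborhood theorem, this is a model for a neighborhood of $\Sigma$ in $X$.

The complement of $\Sigma$ is {\it Weinstein} if $\omega$ has a primitive $\lambda$ on $X\setminus\Sigma$ that equals $\lambda_0$ near $\Sigma$ in such a model, and whose Liouville field $Z$ is gradient-like for a Morse function $\phi$. We take the structure near the critical points to be that of the standard Weinstein handles, as can be arranged by a local homotopy (\cite{CE}, Chapter 12). Thus $4\pi Z$ is the gradient of $\phi$ for a flat K\"ahler metric near each critical point.

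We first check that the multiples of $\Sigma$ are well defined.

\begin{lemma}\label{local}
Let $k\geq2$, and let $v$ be a section of $\pi^*\nu^k$ near $\Sigma$ such that $|\db v|<|\partial_{T\Sigma}v|$ at every zero of $v|_\Sigma$. For small $\epsilon>0$, the zero set of $w^k+\epsilon v$ is symplectic. Its symplectic isotopy class does not depend on $v$.
\end{lemma}

\begin{proof}
Work in local holomorphic coordinates $(z,w)$. Near a zero of $v|_\Sigma$, the term $w^k$ contributes neither to $\db$ nor to the derivative in $z$. So the hypothesis gives $|\db(w^k+\epsilon v)|<|\partial(w^k+\epsilon v)|$ there. On the rest of the zero set we have $|w|^k\geq c\epsilon$. There $\partial(w^k)$ has size at least $c\epsilon^{(k-1)/k}$, which dominates all the terms of order $\epsilon$. These estimates are uniform in compact families of sections $v$.

The segment from $v$ to $\pi^*(v|_\Sigma)$ satisfies the hypothesis, so we may assume that $v=\pi^*a$ as in (\ref{multiple}). Finally, the sections $a$ with nondegenerate positive zeros form a connected space. Indeed, two of them can be deformed to agree near their zeros. Their ratio is then a map $\Sigma\to\C^*$, whose homotopy class can be changed arbitrarily by moving zeros around loops.
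\end{proof}

The Weinstein hypothesis is used only through the following lemma.

\begin{lemma}\label{exact}
If $X\setminus\Sigma$ is Weinstein, there are a compatible $J$, a line bundle $L$ with curvature $-2\pi i\omega$, and a section $s$ of $L$ vanishing exactly on $\Sigma$, such that $\db s=0$ on all of $X$. Near $\Sigma$, the structure $J$ is that of the model, $L$ is the holomorphic bundle $\pi^*\nu$, and $s=w$.
\end{lemma}

\begin{proof}
Replace $\phi$ by $(1-\chi)\phi+\chi(\phi_0+A)$. Here $\chi$ is a nondecreasing function of $\phi_0$, supported in the model neighborhood and equal to $1$ near $\Sigma$, and $A$ is a large constant. Then $d\phi(Z)>0$ still holds away from the critical points.

We want a compatible $J$ with $\lambda=-\frac1{4\pi}d\phi\circ J$. Near $\Sigma$ and near the critical points such a $J$ is given. At any other point, $Z$ and the Hamiltonian vector field of $\phi$ span a symplectic plane, since $d\phi(Z)>0$. The equation prescribes a compatible $J$ on this plane and leaves it free on the symplectic orthogonal. The space of choices is contractible, so $J$ extends to $X$.

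Over $X\setminus\Sigma$, let $L$ be the trivial bundle with connection $d-2\pi i\lambda$, and let $s=e^{-\phi/2}$. Then $\nabla s=-(\partial\phi)s$. Near $\Sigma$, this is the bundle $\pi^*\nu$ with its metric multiplied by $e^{-|w|^2-A}$, its Chern connection, and the section $w$. So $L$ and $s$ extend over $\Sigma$.
\end{proof}

We use these $J$ and $L$ in Section 2, with $E$ trivial. On $X\setminus\Sigma$ put
$$
\beta=-k\,\partial\phi,\qquad m=(1+|\beta|^2)^{1/2},
$$
so that $\nabla s^k=\beta s^k$. Let $U$ be a fixed small neighborhood of $\Sigma$, and write $d=d_k(\cdot,\Sigma)$.

Outside $U$ we have $m\leq C\sqrt k$, and $|\nabla^j\beta|\leq C$ for $j\geq1$. On $U$, the norm $|\beta|$ is comparable to $k/d$, and $|\nabla^j\beta|\leq C|\beta|d^{-j}$. Hence, on any region $\{d\geq c\}$,
\begin{equation}\label{beta}
m\leq Ck,\qquad|\nabla^j\beta|\leq Cm\quad(j\leq3).
\end{equation}
In particular, $m$ varies by a bounded factor on small balls in such a region.

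For a section $v$ of $L^k$ define
$$
G(v)=\partial v-v\beta=s^k\,\partial(v/s^k).
$$
Let $P$ be the endomorphism of the $(1,0)$-forms that multiplies $\beta$ by $1/m$ and is the identity on the orthogonal complement of $\beta$. Explicitly, $P=1-\beta\beta^*/(m+m^2)$. Put
$$
\hat G(v)=PG(v)=P\partial v-v\beta/m.
$$
Then $|\hat G(v)|\leq|G(v)|$, and the two have the same zeros. The $j$-th derivatives of $P$ and of $\beta/m$ with respect to $\beta$ are $O(m^{-j})$. By (\ref{beta}), $\hat G$ is therefore a first order operator whose coefficients are bounded in $C^3$ on $\{d\geq c\}$.

\begin{proposition}\label{crit}
There is a Donaldson section $u$ of $L^k$ satisfying {\rm(\ref{rel})}, with $\db u=O(k^{-\infty})$ on $U$, and with the following property. The zeros of $G(u)$ form a finite set $\Pi$. Its points are at distance at least $c$ from each other and from $\Sigma$, and
\begin{equation}\label{lower}
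|G(u)(y)|\geq c\min\big(1,d_k(y,\Pi)\big)\qquad\mbox{for all }y\in X\setminus\Sigma.
\end{equation}
\end{proposition}

\begin{proof}
Start with a section $u$ satisfying (\ref{rel}), constructed as in Section 2. Where $0<d\leq2$, we have $m\geq ck$, and the complex line $\ker\beta$ is within $O(k^{-1/2})$ of the tangent space of $\Sigma$ at the nearest point. There
$$
|\hat G(u)|\geq c\big(|u|+|\partial_{\ker\beta}u|\big)-C/m.
$$
By (\ref{rel}), there is $c_0>0$ such that $|\hat G(u)|\geq c$ on $\{0<d\leq2c_0\}$. This inequality and (\ref{rel}) survive small perturbations of $u$.

We now apply Proposition \ref{global} with $\rho=1$ and $S=\{d\geq c_0\}$. We take for $Q(v,y)$ the sum of $|\hat G(v)|$ and the least singular value of $\nabla\hat G(v)$ at $y$. Let us verify $(*)$ at a point $x\in S$.

The linear map $(v,\partial v)\mapsto\hat G(v)$ at $x$ has an isometric right inverse, because $P^2+\beta\beta^*/m^2=1$. So there are combinations $e_1,e_2$ of the peak sections at $x$, with bounded coefficients, such that $\hat G(e_1),\hat G(e_2)$ are orthonormal at $x$. They remain a uniformly independent pair on a ball of small fixed radius. On this ball write
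$$
G(v)=f_1G(e_1)+f_2G(e_2).
$$
The map $f=(f_1,f_2)$ is bounded in $C^2$, since the same identity holds with $\hat G$ in place of $G$. We claim that $\db f=O(k^{-1/2})$ in $C^1$.

For a function $q$ on the ball, write $\partial q=q_1\partial z_1+q_2\partial z_2$. Suppose that $dq=O(K)$ and $\db q=O(Kk^{-1/2})$, both in $C^2$. Then $q_j$ differs from the coordinate derivative $\partial q/\partial z_j$ by $O(Kk^{-1/2})$ in $C^2$. Since coordinate derivatives commute, $\db q_j=O(Kk^{-1/2})$ in $C^1$.

This applies with $K=1$ to $q=v/e_x$, for any $1$-bounded section $v$. It applies with $K=m(x)$ to $\psi=\log(s^k/e_x)$, by (\ref{beta}) and because $\db s=0$. Now $G(qe_x)=(\partial q-q\,\partial\psi)e_x$, and so
$$
G(qe_x)\wedge G(q'e_x)=W(q,q')\,e_x^2\,\partial z_1\wedge\partial z_2,\qquad
W(q,q')=\det\begin{pmatrix}1&\psi_1&\psi_2\\q&q_1&q_2\\q'&q'_1&q'_2\end{pmatrix}.
$$
After dividing the first row by $m(x)$, all entries are bounded in $C^2$, and their $\db$ is $O(k^{-1/2})$ in $C^1$. By Cramer's rule, $f_1$ and $f_2$ are ratios of such determinants. Their common denominator $W(e_1/e_x,e_2/e_x)/m(x)$ is bounded away from zero, because $\det P=1/m$ and $\hat G(e_1),\hat G(e_2)$ are uniformly independent. This proves the claim.

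Subtracting $p_1e_1+p_2e_2$ from $v$ replaces $f$ by $f-p$. Hence (C), applied after rescaling $f$ and the ball by constants, gives $(*)$.

Proposition \ref{global} now yields a small perturbation of $u$, which we still call $u$, with $Q(u,\cdot)\geq c$ on $S$. The section $\hat G(u)$ of a real rank $4$ bundle is bounded in $C^2$ on $S$, and it is bounded away from zero on $\{0<d\leq2c_0\}$. The inverse function theorem gives the assertions about $\Pi$, and it gives (\ref{lower}) for $\hat G(u)$, hence for $G(u)$.

Finally, $u$ is a combination of $O(k^2)$ peak sections with bounded coefficients. Those whose support meets $U$ are centered where $J$ is integrable. So $\db u=O(k^{-\infty})$ on $U$, by (B).
\end{proof}

\begin{theorem}\label{root}
If $X\setminus\Sigma$ is Weinstein, then for large $k$ the multiple $k\Sigma$ is symplectically isotopic to a Donaldson surface for $L^k$.
\end{theorem}

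\begin{proof}
Let $u$ be given by Proposition \ref{crit}, and put $G=G(u)$ and $F=u/s^k$. We want to move the zero set of $u$ through the level sets $F=-\tau$, $\tau\geq0$. These are symplectic except possibly at points of
$$
R=\{y\in X\setminus\Sigma:\ |G(y)|\leq4|\db u(y)|\}.
$$
We first show that $R$ consists of small clusters on which $F$ is almost constant. We then rotate the values of $F$ on these clusters off the negative real axis.

Let $y\in R$. By (\ref{lower}), $y$ is within $O(k^{-1/2})$ of a unique point $x\in\Pi$. Write $m=m(x)$ and $\epsilon=\min(k^{-1/2},1/m)$. We have $|\db u|\leq C\epsilon$ near $x$: outside $U$ because $m\leq C\sqrt k$, and inside $U$ because $m\leq Ck$ and $\db u=O(k^{-\infty})$. By (\ref{lower}) again, $y=\exp_x(\zeta)$ with $|\zeta|\leq C\epsilon$. We claim that
\begin{equation}\label{blob}
F(x)\neq0,\qquad F(y)/F(x)=1+O(\epsilon).
\end{equation}

Trivialize all bundles by parallel transport along the geodesic from $x$ to $y$. At $x$ we have $\partial u=u\beta$. Since $c\leq|u|+|\partial u|\leq C$, the norm $|u(x)|$ is comparable to $1/m$. In particular $F(x)\neq0$, and $|u(y)|\leq C/m+C\epsilon\leq C/m$. By (\ref{beta}), $|\beta(y)-\beta(x)|\leq Cm\epsilon$. Hence
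$$
(u(y)-u(x))\,\beta(x)=\partial u(y)-\partial u(x)-u(y)(\beta(y)-\beta(x))-G(y)=O(\epsilon).
$$
We also have $u(y)-u(x)=O(\epsilon)$. Together these give $u(y)-u(x)=O(\epsilon/m)$, that is, $u(y)/u(x)=1+O(\epsilon)$.

On the other hand, Taylor's formula gives
$$
u(y)-u(x)=u(x)\,\beta_x(\zeta)+O(\epsilon^2).
$$
It follows that $\beta_x(\zeta)=O(\epsilon+m\epsilon^2)=O(\epsilon)$. Integrating $\nabla s^k=\beta s^k$ along the geodesic, we get
$$
s^k(y)/s^k(x)=\exp\big(\beta_x(\zeta)+O(m\epsilon^2)\big)=1+O(\epsilon).
$$
This proves (\ref{blob}).

Fix $r>0$, independent of $k$, such that the balls $B(x,2r)$, $x\in\Pi$, have closures disjoint from each other and from $\Sigma$. Let $\theta>0$ be a small constant. For each $x\in\Pi$ choose $\theta_x\in\{0,\theta\}$ so that $e^{i\theta_x}F(x)$ makes an angle of at least $\theta/2$ with the negative real axis. Let $\chi$ be a real function, supported in these balls, equal to $\theta_x$ on $B(x,r)$, and with $|d\chi|\leq C\theta$. By (\ref{lower}), $|G|\geq c$ wherever $d\chi\neq0$. So we can fix $\theta$, independent of $k$, such that $|u\,d\chi|\leq|G|/4$ on $X\setminus\Sigma$.

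Consider the sections
$$
\sigma_\tau=e^{i\chi}u+\tau s^k,\qquad0\leq\tau<\infty.
$$
By (\ref{blob}), for large $k$ the function $e^{i\chi}F$ takes no value in $(-\infty,0]$ on $R$. Thus no $\sigma_\tau$ vanishes at a point of $R$.

At a zero of $\sigma_\tau$ outside $\Sigma$, we have $\tau s^k=-e^{i\chi}u$, and therefore
$$
\nabla\sigma_\tau=e^{i\chi}\big(G+\db u+iu\,d\chi\big).
$$
As the point is not in $R$, this gives $|\db\sigma_\tau|<|G|/2<|\partial\sigma_\tau|$. At a zero on $\Sigma$ we have $u=0$ and $\nabla\sigma_\tau=\nabla u$, so again $|\db\sigma_\tau|<|\partial\sigma_\tau|$.

The zero sets of the $\sigma_\tau$ therefore form a symplectic isotopy. For $\tau=0$ we get the Donaldson surface $\{u=0\}$. For fixed $k$ and large $\tau$, the zero set lies so close to $\Sigma$ that it is given by $w^k+\tau^{-1}u=0$. By (\ref{rel}) and Lemma \ref{local}, this surface is symplectically isotopic to $k\Sigma$.
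\end{proof}

\begin{proof}[Proof of Theorem \ref{cable}]
Rescale $\omega$ so that $[\omega]$ is dual to $a_0[\Sigma_0]=a_1[\Sigma_1]$. Apply Theorem \ref{root} to $\Sigma_i$ and the form $\omega/a_i$, and let $L_i$ be the corresponding bundle. The bundles $L_0^{a_0}$ and $L_1^{a_1}$ are isomorphic to a single bundle $L$, and both have curvature $-2\pi i\omega$. So $ka_0\Sigma_0$ and $ka_1\Sigma_1$ are symplectically isotopic to Donaldson surfaces for $L^k$. The theorem follows from (A).
\end{proof}

\begin{proof}[Proof of Corollary \ref{alg}]
By Theorems \ref{absorb} and \ref{root} and by (A), it is enough to find holomorphic Donaldson sections of $E\otimes L^k$, where $J$ is the complex structure of $X$ and $E,L$ are holomorphic. This is done as in \cite{D1}. Apply Proposition \ref{global}, case (a), to the zero section, using cutoffs of holomorphic sections as peak sections. The resulting Donaldson section has $\db$ of size $O(k^{-\infty})$. By H\"ormander's $L^2$ estimate and elliptic regularity, it lies within $O(k^{-\infty})$, in $C^3$, of a holomorphic section. The latter is again a Donaldson section.
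\end{proof}

Theorem \ref{sum} is a property of symplectic surfaces, and it fails for smooth ones. Let $\Sigma_K$ be obtained from a symplectic surface $\Sigma$ by rim surgery along a nonseparating curve away from $H$, using a knot $K$ with nontrivial Alexander polynomial. Then $\Sigma_K\#H$ is obtained from $\Sigma\#H$ by the same surgery. Suppose that $X$ and the complement of $\Sigma\#H$ are simply connected, and that $\Sigma\#H$ has nonnegative self-intersection. Then $\Sigma_K\#H$ is not isotopic to any symplectic surface, by \cite{FS2}. Thus rim surgery survives stabilization, while the knotting of the tori of \cite{FS1} and \cite{V1} does not. Our lower bound for the degree of $H$ depends on the two surfaces, and we do not know whether it can be chosen to depend only on their homology class.

\end{document}
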